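\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cla}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\title{Anderson--Bernoulli localization in the whole impurity band on the 2D lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Anderson model on $\Z^2$ whose potential equals $0$ with probability $p$ and $\bar V$ otherwise. For every $\bar V>8$ and all small $p$, we prove Anderson localization in the entire band $[0,8]$, with no exceptional energies. The decay rate does not depend on $p$. At the centre of the band, where nearly all impurities are in resonance, localization is deduced from a new theorem on a random assignment problem.
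\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main result}
Fix $\bar V>0$ and $p\in(0,1)$. Let $V(x)$, $x\in\Z^2$, be independent, with $\Prob(V(x)=0)=p$ and $\Prob(V(x)=\bar V)=1-p$. We consider
\[
H=-\Delta+V,\qquad \Delta u(x)=\sum_{|y-x|_1=1}(u(y)-u(x)).
\]
A site with $V(x)=0$ is called a \emph{well}. The spectrum of $H$ is almost surely $[0,8]\cup[\bar V,\bar V+8]$. For $\bar V>8$, the interval $[0,8]$ is a separate band created by the wells, the \emph{impurity band}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\bar V>0$ and let $I\subset(-\infty,\bar V)$ be a compact interval. There are $p_0,\gamma>0$, depending only on $\bar V$ and $I$, such that for each $p\in(0,p_0)$ the following holds almost surely. Every polynomially bounded solution of $Hu=Eu$ with $E\in I$ satisfies
\[
\sup_{x\in\Z^2}e^{\gamma|x|}|u(x)|<\infty .
\]
In particular, if $\bar V>8$ and $p$ is small, then $H$ has pure point spectrum with exponentially decaying eigenfunctions in the whole band $[0,8]$.
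\end{theorem}

The last sentence follows from the first by Schnol's theorem \cite[Section 7]{Kir}.

\begin{rem}
Conjugation by $(-1)^{x_1+x_2}$ exchanges the two bands and replaces $p$ by $1-p$, as in \cite{Li}. So the whole upper band is localized when $p$ is close to $1$.
\end{rem}

\begin{rem}
Our $p_0$ depends on $\bar V$ and is not explicit. We do not settle the case $p=\frac12$ studied in \cite{Li}. We also make no claim for $d\ge3$, where Lemma \ref{lem:uc} below is false.
\end{rem}

The absence of transport in an impurity band of low density is the problem of Anderson's original paper \cite{And}. For identical impurities at random positions it is Lifshitz's model \cite{Lif}.

In one dimension, Bernoulli potentials are localized at all energies \cite{CKM}. In higher dimensions, localization near the bottom of the spectrum was proved by Bourgain and Kenig in the continuum \cite{BK}, by Ding and Smart on $\Z^2$ \cite{DS}, by Li and Zhang on $\Z^3$ \cite{LZ}, and by Li, Liu and Zhang on every $\Z^d$ \cite{LLZ}. Localization at all energies is known at large disorder for the uniform law on a large finite set \cite{Imb}. A recent preprint \cite{OAI} proves pure point spectrum on $\Z^2$ for the uniform law on any interval. Neither result covers two-point laws.

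The closest earlier work is that of Li \cite{Li}. For $p$ near $\frac12$ and large $\bar V$, he proved localization on $\Z^2$ outside small intervals around finitely many Dirichlet eigenvalues, and he conjectured that it also holds inside them. His argument, like those at the spectral edge, starts from the rarity of resonances. In the excluded intervals resonances are not rare. For small $p$ these intervals are the main issue: most wells are isolated, so most states of the band lie next to the single energy at which one well has a bound state. Theorem \ref{thm:main} includes that energy. To our knowledge it is the first proof of localization in a full band for a two-valued potential on $\Z^d$ with $d\geq2$.

We deduce it from a finite-volume estimate. Put $\ell=\lceil p^{-1/2}\rceil$, the typical distance between wells. Write $|x|=\|x\|_\infty$, $Q_r(z)=\{x\in\Z^2:|x-z|\le r\}$ and $\|u\|_S=\max_S|u|$.

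\begin{defn}\label{def:good}
A point $z\in\ell\Z^2$ is \emph{$(L,\gamma)$-good} at energy $E$ if $Q_{\ell L}(z)$ contains at most $L^3$ wells, and every $u:\Z^2\to\R$ satisfies
\begin{equation}\label{eq:good}
\|u\|_{Q_\ell(z)}\le e^{\ell\sqrt L}\,\|(H-E)u\|_{Q_{\ell L}(z)}+e^{-\gamma\ell L}\,\|u\|_{Q_{\ell L+1}(z)} .
\end{equation}
Otherwise $z$ is \emph{bad}. This depends only on $V$ in $Q_{\ell L}(z)$.
\end{defn}

\begin{theorem}\label{thm:msa}
There are an integer $L_0\ge2$ and $p_0,\gamma_*>0$ such that, with $L_{k+1}=L_k^{50}$, for all $p<p_0$, $E\in I$, $k\ge0$ and $z\in\ell\Z^2$,
\[
\Prob[z\text{ is $(L_k,\gamma_*)$-good at energy }E]\ge1-L_k^{-200}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:msa}]
We adapt the argument of \cite{vDK}. Fix $p$, and let $L=L_k$ with $k$ large. Let $\Sigma_k(z)$ be the set of $E\in I$ for which some nonzero $u$ on $Q_{\ell L+1}(z)$ solves $Hu=Eu$ on $Q_{\ell L}(z)$ and satisfies
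\[
\|u\|_{\ell^2(Q_\ell(z))}\ge e^{-\gamma_*\ell L/2}\|u\|_{\ell^2(Q_{\ell L+1}(z))}.
\]
Theorem \ref{thm:msa} gives $\Prob[E\in\Sigma_k(z)]\le L^{-200}$ for each $E\in I$.

Solutions are parametrized by their values on the two leftmost columns and the top and bottom rows. The parametrization is polynomial in $E$, of degree at most $C\ell L$. The condition $E\notin\Sigma_k(z)$ says that a quadratic form in these parameters is positive definite. By Sylvester's criterion, $\Sigma_k(z)$ is therefore a union of at most $C(\ell L)^3$ closed intervals. If two such unions meet, an endpoint of one lies in the other. By independence,
\[
\Prob[\Sigma_k(z)\cap\Sigma_k(z')\ne\emptyset]\le C\ell^3L^{-197}\qquad\text{if }|z-z'|>2\ell L .
\]
Apply the Borel--Cantelli lemma. Almost surely, for every $z$ and all large $k$, these intersections are empty whenever $2\ell L_k<|z'-z|\le12\ell L_{k+1}$.

Let $u\neq0$ be a polynomially bounded solution with $E\in I$, and choose $z$ such that $u$ does not vanish identically on $Q_\ell(z)$. Then $E\in\Sigma_k(z)$ for large $k$, so $E\notin\Sigma_k(z')$ for all $z'$ as above. For these $z'$ we get $\|u\|_{Q_\ell(z')}\le e^{-\gamma_*\ell L_k/3}\|u\|_{Q_{\ell L_k+1}(z')}$. If $6\ell L_k\le|x-z|\le6\ell L_{k+1}$, this inequality can be iterated at least $|x-z|/(4\ell L_k)$ times starting from $x$. The theorem follows with $\gamma=\gamma_*/20$.
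\end{proof}

\subsection{Outline}
We use multi-scale analysis \cite{FS}. Both of its inputs have to be uniform as $p\to0$.

The first input is the initial scale. Let $M$ be the matrix that describes tunnelling between the wells of a box. Its off-diagonal entries are about $e^{-\ell\|x-y\|}$, for a certain norm and with positions measured in units of $\ell$. At the centre of the band its diagonal vanishes, so there is no small parameter for a perturbation expansion. However, as $p\to0$, every minor of $M$ is controlled by its largest term, which solves an assignment problem. Decay of $M^{-1}$ then follows from Theorem \ref{thm:assign} below.

The second input is a Wegner-type estimate. We count the solutions that keep decaying as one moves away from a resonant region, and show that one added well lowers the count. Removing resonances step by step is an idea from \cite{Imb}; see also the martingale argument in \cite{LSZ}. A prescribed site is a well only with probability $p$, so we need about $\ell^2$ sites at which the new well would work. They are supplied by unique continuation in the regions between wells, which we prove with the polynomial method of \cite{BLMS}.

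\subsection{A random assignment problem}
Let $\|\cdot\|$ be a strictly convex norm on $\R^2$ that is real analytic away from $0$, and let $\kappa\ge0$. For a finite set $X\subset\R^2$ put
\[
w(x,y)=\|x-y\|\quad(x\ne y),\qquad w(x,x)=\kappa .
\]
The \emph{cost} of a bijection $\sigma$ between subsets of $X$ is $\sum_u w(u,\sigma u)$. Let $Z(X)$ be the least cost of a permutation of $X$.

\begin{theorem}\label{thm:assign}
Fix the norm and $P>0$. Let $L$ be large, let $\kappa\ge0$ be arbitrary, and let $X$ be a Poisson process of unit intensity in $[-L,L]^2$. With probability at least $1-L^{-P}$, for all $x,y\in X$, every bijection $X\setminus\{y\}\to X\setminus\{x\}$ has cost at least $Z(X)-L^{1/5}$. If moreover $|x|\le L/4$ and $|y|\ge L/2$, the cost is at least $Z(X)+L^{5/7}$.
\end{theorem}

The main step is to show that deleting a point changes the optimal permutation only nearby. The change runs along an alternating path. We cut this path by moving two of its points into a tiny triangle with a third, without changing the dual solution at any other point. A long path can be cut in many ways, but the result can be repaired in only a bounded number of ways. Hence long paths are rare.

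This is a local modification argument in the spirit of \cite{AG}. The idea that an optimal path can stop at each step with positive probability appears in W\"astlund's analysis of mean-field matching \cite{Was}.

\subsection{Notations}
In Sections 2--4, the constants $C,c>0$ and the meaning of ``$L$ large'' depend only on $\bar V$ and $I$, never on $p$ or $E$. We assume $p\le\frac12$, and note that $\ell^{-2}\le p\le4\ell^{-2}$. We write $H_0=-\Delta+\bar V$.

\subsection*{Organization of remaining text}
Section 2 derives the initial estimate from Theorem \ref{thm:assign}. Section 3 contains the Wegner estimate, and Section 4 the proof of Theorem \ref{thm:msa}. Section 5, which is independent of the others, proves Theorem \ref{thm:assign}.

\section{Initial scale}
\subsection{The matrix of the wells}
For $E<\bar V$ let $g_E(x)=(H_0-E)^{-1}(0,x)$. This function is positive and strictly increasing in $E$. Define
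\[
\|x\|_E=\max\{\theta\cdot x:\ 2\cosh\theta_1+2\cosh\theta_2\le4+\bar V-E\}.
\]
The convex body in this formula has an analytic boundary of positive curvature. So $\|\cdot\|_E$ is a strictly convex norm, analytic away from $0$. It is classical (see \cite{MS} for sharp asymptotics) that
\begin{equation}\label{eq:g}
g_E(x)\le g_E(0)e^{-\|x\|_E},\qquad -\log g_E(x)=\|x\|_E+o(|x|).
\end{equation}
Indeed, $g_E/g_E(0)$ is supermultiplicative, and $\sum_xg_E(x)e^{\theta\cdot x}$ converges exactly in the interior of the body. By monotonicity in $E$, \eqref{eq:g} is uniform on $I$. At most one energy $e_0$ satisfies $g_{e_0}(0)=1/\bar V$. This is the bound state energy of a single well.

Let $W$ be the set of wells in $Q_{\ell L}(0)$. Put $H_W=H_0-\bar V\mathbf 1_W$ and
\[
M=\big(g_E(x-y)-\bar V^{-1}\delta_{xy}\big)_{x,y\in W}.
\]
If $M$ is invertible, the resolvent identity gives
\begin{equation}\label{eq:BS}
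(H_W-E)^{-1}(a,b)=g_E(a-b)-\sum_{x,y\in W}g_E(a-x)M^{-1}(x,y)g_E(y-b).
\end{equation}

\subsection{Initial scale analysis}
\begin{prop}\label{prop:init}
For every large integer $L$ there is $p_0>0$ such that, for $p<p_0$ and $E\in I$, the origin is $(L,L^{-1/3})$-good with probability at least $1-L^{-200}$.
\end{prop}

\begin{proof}
Suppose the conclusion fails along a sequence $p\to0$, with energies $E_p$. Pass to a subsequence along which
\[
E_p\to E,\qquad -\ell^{-1}\log|g_{E_p}(0)-\bar V^{-1}|\to\kappa\in[0,\infty].
\]
The sets $W/\ell$ converge in law to a unit Poisson process $X$ in $[-L,L]^2$, and we couple them to converge almost surely. We may assume $2\le|X|\le5L^2$, at a cost of probability $e^{-cL^2}$. By \eqref{eq:g},
\[
-\ell^{-1}\log|M(x,y)|\to w(x,y),
\]
where $w$ is built from $\|\cdot\|_E$ and $\kappa$. We claim that, outside an event of probability $L^{-201}$ and for all small $p$,
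\begin{equation}\label{eq:Minv}
|M^{-1}(x,y)|\le
\begin{cases}
e^{2\ell L^{1/5}}&\text{for all }x,y\in W,\\
e^{-\ell L^{7/10}}&\text{if }|x|\le\ell L/4,\ |y|\ge\ell L/2.
\end{cases}
\end{equation}

If $\kappa=0$, the identity permutation dominates $\det M$. Every term of the $(x,y)$ cofactor contains a path from $x$ to $y$, so Cramer's rule gives $|M^{-1}(x,y)|\le e^{-c|x-y|+o(\ell)}$. This implies \eqref{eq:Minv}.

If $\kappa>0$, then $E=e_0$, so only one norm is involved. When $\kappa=\infty$, replace it by a finite value so large that no optimal permutation has a fixed point. This changes neither the leading terms of $\det M$ nor the validity of upper bounds on the other terms. Almost surely, the optimal permutation is unique up to reversing cycles (Section \ref{sec:pack}). Since $M$ is symmetric, reversing a cycle does not change the corresponding term of $\det M$. The leading terms therefore do not cancel, and $|\det M|=e^{-\ell Z(X)+o(\ell)}$. The terms of a cofactor are indexed by the bijections in Theorem \ref{thm:assign}. That theorem and Cramer's rule give \eqref{eq:Minv}.

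By \eqref{eq:g}, \eqref{eq:BS} and \eqref{eq:Minv}, all entries of $(H_W-E_p)^{-1}$ are at most $e^{3\ell L^{1/5}}$. Those with $|a|\le\ell$ and $|b|\ge\ell L$ are at most $e^{-\ell L^{7/10}/2}$. Let $\chi$ be the indicator of $Q_{\ell L}(0)$. Then $(H_W-E_p)(\chi u)$ is the sum of $\chi(H-E_p)u$ and a function which is supported on $\ell L\le|b|\le\ell L+1$ and bounded by $C\|u\|_{Q_{\ell L+1}(0)}$. This gives \eqref{eq:good} with $\gamma=L^{-1/3}$. The lower limit of the probability that the origin is good is thus at least $1-2L^{-201}$, a contradiction.
\end{proof}

\section{Wegner estimate}
Throughout this section $E\in I$ is fixed, $L$ is large, and $\gamma\ge\frac12L^{-1/3}$. ``Good'' means $(L,\gamma)$-good. We put
\[
K=e^{\ell\sqrt L},\qquad \eps=e^{-\gamma\ell L}\le K^{-30}.
\]
Any fixed power of $\ell L$, and any factor $e^{C\ell}$, is at most $K$.

\subsection{Auxiliary lemmas}
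Let $e$ be one of the four unit coordinate vectors, and let $e'$ be a unit vector orthogonal to it. The equation at $x+e$ gives the usual \emph{cone property}: for some $y\in\{x+e,\ x+e\pm e',\ x+2e\}$,
\begin{equation}\label{eq:cone}
|u(x)|\le C\big(|u(y)|+|(H-E)u(x+e)|\big).
\end{equation}
Also, if $H_0u=Eu$ at $x$, then
\begin{equation}\label{eq:max}
|u(x)|\le\lambda\max_{|y-x|_1=1}|u(y)|,\qquad \lambda=\max_{E\in I}\frac4{4+\bar V-E}<1 .
\end{equation}

\begin{lemma}\label{lem:uc}
If $\rho\ge1$ and $H_0u=Eu$ on $Q_\rho(x)$, then $|u|\ge e^{-C\rho}|u(x)|$ at $c\rho^2$ or more sites of $Q_\rho(x)$.
\end{lemma}

\begin{proof}
Use the coordinates $s=x_1+x_2$ and $t=x_1-x_2$, and call a level set of $t$ a row. The equation reads
\[
(4+\bar V-E)u(s,t)=\sum_{\pm,\pm}u(s\pm1,t\pm1).
\]

\begin{cla}\label{cla:ext}
There is a constant $A$ with the following property. Let $\beta\ge2$ and $\alpha\ge A\beta$, and let $u$ solve the equation at the interior points of $[0,\alpha]\times[0,\beta]$. If $|u|\le1$ on rows $0$ and $1$ and on half of row $\beta$, then $|u|\le e^{C\alpha}$ on the rectangle.
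\end{cla}

\begin{proof}[Proof of the claim]
Let $u_1$ be the solution which equals $u$ on rows $0,1$ and vanishes at the leftmost point of each later row. Solving for $u_1(s+1,t+1)$ shows that $|u_1|\le e^{C\alpha}$. The difference $v=u-u_1$ vanishes on rows $0,1$. By induction on $t$, the function $(\sqrt{-1})^{-s}v(s,t)$ is a polynomial in $s$ of degree at most $t$.

Suppose a polynomial of degree at most $\beta$ is bounded by $1$ at $\alpha/10$ integer points of $[0,\alpha]$. Lagrange interpolation at $\beta+1$ of these points, spaced at least $\alpha/(40\beta)$ apart, bounds it by $C_0^\beta$ on $[0,\alpha]$, where $C_0$ is absolute. Hence $|v|\le e^{C\alpha}$ on row $\beta$.

Let $N$ be the maximum of $|v|$ on the rectangle. Iterating \eqref{eq:max} gives $|v|\le e^{C\alpha}+\lambda^{\alpha/3}N$ when $\alpha/3\le s\le2\alpha/3$. Interpolating on each row, we get $N\le C_0^\beta(e^{C\alpha}+\lambda^{\alpha/3}N)$. For large $A$ the last term can be absorbed.
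\end{proof}

We may assume that $\rho$ is large. By scaling, it suffices to show that $|u(x)|\le e^{C\rho}$ whenever $B=\{y\in Q_\rho(x):|u(y)|>1\}$ has at most $c_2\rho^2$ points. Fix a small $c_1=c_1(A)$, and then a small $c_2$. By the Hardy--Littlewood maximal inequality, there is $z\in Q_{\rho/100}(x)$ such that $|B\cap T_\alpha|\le c_1\alpha^2$ for all $\alpha\ge1$. Here $T_\alpha$ is the square of half-side $\alpha$ about $z$ in the coordinates $(s,t)$. In particular $|u|\le1$ on $T_{100A}$.

Suppose $|u|\le N$ on $T_\alpha$, where $N\ge1$ and $100A\le\alpha\le\rho/10$. Consider the translates of the top side of $T_\alpha$ at distances between $\alpha/(10A)$ and $\alpha/(5A)$ above it. One of them has at least half of its points outside $B$, so Claim \ref{cla:ext} extends the bound up to it. Do the same downwards, and then to the left and to the right. This gives $|u|\le e^{C\alpha}N$ on $T_{(1+1/(10A))\alpha}$. We repeat until $\alpha\ge\rho/20$, when $x\in T_\alpha$. The values of $\alpha$ used sum to at most $C\rho$.
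\end{proof}

\begin{lemma}\label{lem:sites}
Suppose that $Hu=Eu$ on $Q_{5\ell}(x)$ and that this square has at most $L^3$ wells. For each coordinate direction $e$ there is a set $Y\subset Q_{5\ell}(x)$ such that $p|Y|\ge cL^{-6}$, and
\[
(y-x)\cdot e\ge0,\qquad |u(y)|\ge|u(x)|/K\qquad(y\in Y).
\]
If $\ell>10L^3$, then $Y$ contains no well.
\end{lemma}

\begin{proof}
If $\ell\le10L^3$, take $Y=\{x\}$. Otherwise let $\rho=\lfloor\ell/(10L^3)\rfloor$, and make $2\ell$ steps from $x$ using \eqref{eq:cone}. A well is within distance $\rho$ of at most $2\rho+1$ points of this walk. So one of its last $\ell$ points, say $x'$, has no well in $Q_\rho(x')$. Since $|u(x')|\ge e^{-C\ell}|u(x)|$, we can apply Lemma \ref{lem:uc} at $x'$.
\end{proof}

\subsection{Counting decaying solutions}
Fix a centre $z_0\in\ell\Z^2$. Put $b=10\ell L$ and
\[
S_i=\{x:ib\le|x-z_0|<(i+1)b\},\qquad\Lambda_i=\bigcup_{j\le i}S_j,\qquad\|u\|_i=\|u\|_{\ell^2(S_i)} .
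\]
We only use indices $i\le L^{30}$, so that $|S_i|\le K$. The shell $S_i$ is \emph{good} if every $z\in\ell\Z^2$ with $Q_\ell(z)\cap S_i\neq\emptyset$ is good. In that case, for $x\in S_i$ and every $u$,
\begin{equation}\label{eq:point}
|u(x)|\le K\|(H-E)u\|_{Q_{2\ell L}(x)}+\eps\|u\|_{Q_{2\ell L}(x)} .
\end{equation}

\begin{defn}
Let $\mathcal U_i$ be the space of functions with $Hu=Eu$ on $\Lambda_{i+1}$. Let $n_i$ be the largest dimension of a subspace of $\mathcal U_i$ whose nonzero elements all satisfy $\|u\|_{i+1}<\|u\|_i$.
\end{defn}

The number $n_i$ depends only on $V$ in $\Lambda_{i+1}$. If $S_i$ is good, \eqref{eq:point} shows that for $u\in\mathcal U_i$,
\begin{equation}\label{eq:decay}
\|u\|_{i+1}\le\|u\|_i\quad\Longrightarrow\quad\|u\|_i\le K\eps\|u\|_{i-1}.
\end{equation}
In particular $n_i\le n_{i-1}$.

\begin{lemma}\label{lem:rank}
Let $\mathcal N$ be the union of the squares $Q_{\ell L}(z)$ over all bad $z$ such that $Q_\ell(z)$ meets $\Lambda_i$. Then $n_i$ is at most the number of wells in $\mathcal N$.
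\end{lemma}

\begin{proof}
Let $u\in\mathcal U_i$ vanish at these wells, so that $H_0u=Eu$ on $\mathcal N$. Use \eqref{eq:good} at good points and iterate \eqref{eq:max} at bad points. This gives $\|u\|_{\Lambda_i}\le K^{-2}\|u\|_{\Lambda_{i+1}}$, and hence $\|u\|_i\le\|u\|_{i+1}$.
\end{proof}

\subsection{Proof of the Wegner estimate}
\begin{lemma}\label{lem:step}
Let $\mathcal A_m$ be the event that $S_{m-2},\dots,S_{m+3}$ are good and $n_{m-2}=n_{m+2}\ge1$. Then
\[
\Prob\big[\mathcal A_m\,\big|\,V|_{\Lambda_{m-1}}\big]\le1-L^{-15}.
\]
\end{lemma}

\begin{proof}
Fix $V$ on $\Lambda_{m-1}$. This fixes $\mathcal U_{m-2}$ and $n=n_{m-2}$. The event $\mathcal A_m$ depends on the finitely many remaining values in $\Lambda_{m+4}$.

For $V\in\mathcal A_m$, choose an $n$-dimensional space $U(V)\subset\mathcal U_{m+2}$ as in the definition of $n_{m+2}$. By \eqref{eq:decay}, its elements satisfy
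\begin{equation}\label{eq:chain}
\|u\|_{m+3}\le\|u\|_{m+2},\qquad\|u\|_j\le K\eps\|u\|_{j-1}\quad(m-1\le j\le m+2).
\end{equation}
Thus $U(V)$ is a maximal negative definite subspace of $\mathcal U_{m-2}$ for the quadratic form $q(u)=\|u\|_{m-1}^2-\|u\|_{m-2}^2$.

\begin{cla}\label{cla:match}
Let $V,V'\in\mathcal A_m$ and $0\neq u\in U(V)$. There is $u'\in U(V')$ with $\|u'\|_m\le K^3\|u\|_m$ and the following property. If $x\in S_m\cup S_{m+1}$ and $|u(x)|\ge K^{-7}\|u\|_m$, then $|u'(y)|\ge K^{-2}|u(x)|$ for some $y\in Q_{2\ell L}(x)$ such that $y=x$ or $V(y)\ne V'(y)$.
\end{cla}

\begin{proof}[Proof of the claim]
Write $u=u'+v$, where $u'\in U(V')$ and $v$ is $q$-orthogonal to $U(V')$. Maximality gives $q(v)\ge0$, that is, $\|v\|_{m-2}\le\|v\|_{m-1}$. Let $H'$ be the operator with potential $V'$. On $\Lambda_{m+3}$,
\[
(H'-E)v=(V'-V)u,\qquad(H-E)v=(V'-V)u'.
\]
The function $(V'-V)u$ vanishes on $\Lambda_{m-1}$, so by \eqref{eq:chain} it is bounded by $\bar V\|u\|_m$ on $\Lambda_{m+3}$.

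Let $N=\max_{m-1\le j\le m+2}\|v\|_j$. Then $\|v\|_{m-2}\le N$, and by \eqref{eq:chain},
\[
\|v\|_{m+3}\le\|u\|_m+\|u'\|_{m+2}\le2\|u\|_m+N .
\]
Applying \eqref{eq:point} for $H'$ on the four middle shells gives
\[
N\le K^2\|u\|_m+K\eps(2\|u\|_m+N).
\]
Hence $N\le2K^2\|u\|_m$ and $\|u'\|_m\le K^3\|u\|_m$. Now \eqref{eq:point} for $H$ gives
\[
|u(x)-u'(x)|\le K\|(V'-V)u'\|_{Q_{2\ell L}(x)}+\eps K^3\|u\|_m .
\]
The last term is at most $|u(x)|/2$, and the claim follows.
\end{proof}

We may assume that $\mathcal A_m$ is nonempty. Choose $V^*\in\mathcal A_m$, a nonzero $u^*\in U(V^*)$, and $x^*\in S_m$ with $|u^*(x^*)|\ge\|u^*\|_m/K$. The point $x^*$ is fixed from now on.

Let $V\in\mathcal A_m$. Claim \ref{cla:match} gives a nonzero $u\in U(V)$ and a point $x\in Q_{2\ell L}(x^*)\setminus\Lambda_{m-1}$ with $|u(x)|\ge K^{-6}\|u\|_m$. Apply Lemma \ref{lem:sites} at $x$, in a direction $e$ with $(x-z_0)\cdot e=|x-z_0|$. We obtain a set
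\[
Y(V)\subset Q_{3\ell L}(x^*)\setminus\Lambda_{m-1}\quad\text{on which}\quad|u|\ge K^{-7}\|u\|_m .
\]
Let $V^y$ be $V$ with its value at $y$ changed.

\begin{cla}
If $y\in Y(V)$, then $V^y\notin\mathcal A_m$.
\end{cla}

\begin{proof}[Proof of the claim]
Otherwise Claim \ref{cla:match} gives $u'\in U(V^y)$ with $\|u'\|_m\le K^3\|u\|_m$ and $|u'(y)|\ge K^{-9}\|u\|_m$. Green's identity on $\Lambda_{m+2}$, together with \eqref{eq:chain}, gives
\[
\bar VK^{-16}\|u\|_m^2\le\bar V|u(y)u'(y)|\le C\|u\|_{m+2}\|u'\|_{m+2}\le C(K\eps)^4K^3\|u\|_m^2 .
\]
This is impossible, because $\|u\|_m>0$ and $\eps\le K^{-30}$.
\end{proof}

Changing one value multiplies the probability of a configuration by at least $p$. Therefore
\[
\sum_{V\in\mathcal A_m}\ \sum_{y\in Y(V)}\Prob[V^y]\ge cL^{-6}\,\Prob[\mathcal A_m].
\]
Each configuration occurs in this sum at most $CL^8$ times. Indeed, if $\ell>10L^3$, then $y$ is one of the at most $CL^3$ wells of $V^y$ in $Q_{3\ell L}(x^*)$. Otherwise that square has at most $CL^8$ sites. So $\Prob[\mathcal A_m]\le CL^{14}\Prob[\mathcal A_m^c]$, which proves the lemma.
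\end{proof}

\begin{prop}[Wegner estimate]\label{prop:wegner}
Let $r$ be a multiple of $b$ with $10\ell L^{22}\le r\le\ell L^{23}$. The probability that $S_i$ is good for all $r/b\le i\le2r/b+1$, while $n_{r/b}\le L^4$ and $n_{2r/b}\ge1$, is at most $e^{-L^4}$.
\end{prop}

\begin{proof}
Consider $m=r/b+10j$ for $1\le j\le L^{20}$. On the event in question, $n_i$ is nonincreasing in the relevant range. So $\mathcal A_m$ holds for all but at most $L^4$ of these values of $m$. Since $\mathcal A_m$ is determined by $V$ in $\Lambda_{m+4}$, Lemma \ref{lem:step} bounds the probability by
\[
\binom{L^{20}}{L^4}(1-L^{-15})^{L^{20}-L^4}\le e^{-L^4}.\qedhere
\]
\end{proof}

\section{Larger scales}
\begin{prop}\label{prop:induct}
Let $L$ be large, $L'=L^{50}$, and $\frac12L^{-1/3}\le\gamma\le1$. Suppose that at energy $E\in I$ the origin is $(L,\gamma)$-good with probability at least $1-L^{-200}$. Then it is $(L',(1-3/L)\gamma)$-good with probability at least $1-(L')^{-200}$.
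\end{prop}

\begin{proof}
We keep the notation of Section 3. We consider only the points $z\in\ell\Z^2$ with $Q_{\ell L+1}(z)\subset Q:=Q_{\ell L'}(0)$. Put $J=110$ and $r_j=100^j\cdot10\ell L^{22}$ for $0\le j\le J$. With probability at least $1-(L')^{-200}$, the following three statements hold.
\begin{enumerate}
\item There are no $J+1$ bad points at mutual distances greater than $2\ell L$.
\item $Q$ has at most $(L')^3$ wells, and each $Q_{\ell L}(z)$ has at most $L^3$.
\item The event of Proposition \ref{prop:wegner} fails for every centre and every $r_j$.
\end{enumerate}
Indeed, by independence (1) fails with probability at most $(9L^{100}L^{-200})^{J+1}$. The failure probabilities of (2) and (3) are smaller than any power of $L$. Assume (1)--(3).

\medskip\noindent\textbf{Covering the bad points.}
By (1), all bad points lie within $2\ell L$ of at most $J$ centres. Start with $r=r_0$. Whenever two centres are within $8r$ of each other, discard one and multiply $r$ by $100$. We end with $r=r_j$ for some $j$, and with centres more than $8r$ apart, such that every bad point is within $r/2$ of a centre.

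Put $i=2r/b$, and consider a centre $z_0$ with $Q_{4r}(z_0)\subset Q$. Its shells $S_{r/b},\dots,S_{i+1}$ are good. By (1), (2) and Lemma \ref{lem:rank}, $n_{r/b}\le CJL^3\le L^4$. So (3) gives $n_i=0$.

\medskip\noindent\textbf{Crossing a bad region.}
Let $u$ be arbitrary, and put $F=\|(H-E)u\|_Q$. Solving column by column from zero data, we find $v$ with $(H-E)v=(H-E)u$ on $\Lambda_{i+1}$ and $\|v\|_{\Lambda_{i+1}}\le e^{Cr}F$. Since $u-v\in\mathcal U_i$ and $n_i=0$,
\[
\|u\|_i\le\|u\|_{i+1}+e^{Cr}F .
\]
Since $S_{i+1}$ is good,
\[
\|u\|_{i+1}\le K^2F+K\eps\max(\|u\|_i,\|u\|_{i+1},\|u\|_{i+2}).
\]
Combining these two bounds gives
\begin{equation}\label{eq:defect}
\|u\|_{S_i}\le\tfrac12\|u\|_{S_{i+2}}+e^{Cr}F .
\end{equation}
Iterating \eqref{eq:cone} until the walk enters $S_i$ also gives
\begin{equation}\label{eq:inside}
\|u\|_{\Lambda_{i-1}}\le e^{Cr}(\|u\|_{S_i}+F).
\end{equation}

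\medskip\noindent\textbf{Iteration.}
Let $G$ be the complement in $Q$ of the squares $\Lambda_{i-1}$ of all centres. Let $x\in G$ with $|x|\le\ell L'-10r$. We define a next point $x'\in G$.

If $x$ lies in the shell $S_i$ of a centre $z_0$, then \eqref{eq:defect} gives $x'\in G\cap Q_{3r}(z_0)$ with $|u(x)|\le\frac12|u(x')|+e^{Cr}F$. Otherwise $x\in Q_\ell(z)$ for a good $z$. Then \eqref{eq:good} gives $x'$ with $|x'-x|\le\ell(L+2)<b$, so that $x'\in G$, and $|u(x)|\le\eps|u(x')|+KF$.

Start from $x\in G$ with $|x|\le7r$, and iterate until $|x|>\ell L'-10r$. If this never happens, then $|u(x)|\le2e^{Cr}F$. Steps of the first kind stay inside at most $J$ squares of radius $3r$. So before stopping we make at least $(\ell L'-Cr)/(\ell(L+2))$ steps of the second kind. Using \eqref{eq:inside} for the points of $Q_\ell(0)\setminus G$, we obtain
\[
\|u\|_{Q_\ell(0)}\le e^{Cr}F+e^{Cr}\eps^{(\ell L'-Cr)/(\ell(L+2))}\|u\|_Q .
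\]
Since $r\le C\ell L^{22}$, this implies \eqref{eq:good} at scale $L'$ with rate $(1-3/L)\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:msa}]
Fix a large $L_0$, and take $p_0$ from Proposition \ref{prop:init}. Put $\gamma_0=L_0^{-1/3}$ and $\gamma_{k+1}=(1-3/L_k)\gamma_k$. Then $\gamma_k\ge\gamma_*:=\gamma_0/2$ for all $k$, and Proposition \ref{prop:induct} applies at every scale.
\end{proof}

\section{Proof of Theorem \ref{thm:assign}}
In this section constants may depend on the norm and on $P$, but not on $\kappa$ or $L$. We write $B(x,t)$ for the closed ball of $\|\cdot\|$, and $\Omega=[-L,L]^2$. We will prove the theorem with slightly better exponents, so we may rescale the norm to have $\|x\|\le|x|$.

\subsection{Packings and lollipops}\label{sec:pack}
A \emph{packing} of $X$ is a function $\varphi:X\to\R$ with $\varphi(x)+\varphi(y)\le w(x,y)$ for all $x,y$, including $x=y$. We think of $\varphi(x)$ as the radius of a ball about $x$, although it may be negative. An edge or loop is \emph{tight} if equality holds.

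Symmetrizing the dual of the assignment problem gives $Z(X)=2\max_\varphi\sum_x\varphi(x)$. A permutation and a packing are both optimal if and only if all edges of the permutation are tight.

Call $X$ \emph{generic} if no nontrivial integer combination of its distances lies in $\kappa\Z$. This holds almost surely. Indeed, such a combination is analytic on the connected set of configurations of distinct points. It is not constant, because it fails to be differentiable where two suitable points meet.

Let $X$ be generic. An even cycle of tight edges, or two odd cycles in one component, would give an integer relation. So each component of a tight graph has at most one cycle, and this cycle is odd; loops count as odd cycles. An optimal permutation therefore consists of pairs and odd cycles. Its unoriented edges are unique by genericity, and we call them the \emph{cover} of $X$. For generic $X$, any permutation that is tight for some packing gives the cover.

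Let $\varphi^-(x)$ and $\varphi^+(x)$ be the least and greatest values of $\varphi(x)$ over optimal packings. A \emph{minimizer for $x$} is an optimal packing with $\varphi(x)=\varphi^-(x)$. Let $D(x)$ be the component of $x$ in the union of the covers of $X$ and $X\setminus\{x\}$.

\begin{lemma}\label{lem:lp}
Let $X$ be generic and $x\in X$.
\begin{enumerate}
\item $2\varphi^-(x)=Z(X)-Z(X\setminus\{x\})$. The minimizers for $x$ are the packings for which both covers are tight.
\item Only the edges of the two covers are tight for every minimizer. The two covers agree outside $D(x)$.
\item $D(x)$ is a \emph{lollipop}. It consists of a path from $x$, the \emph{stem}, which alternately uses pairs of the two covers, followed by an odd cycle of one of them.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the transportation problem with cost $w$ whose row and column sums are $1$ at $x$ and $2$ elsewhere. It has an integer optimal solution. After adding $1$ at the entry $(x,x)$, this solution splits into two permutation matrices. So the optimal value is $Z(X)+Z(X\setminus\{x\})$. By duality, some packing of $X$ is optimal for both $X$ and $X\setminus\{x\}$. This proves (1).

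The incidence vectors of the edges of a tight graph are linearly independent. So the symmetric version of the transportation problem has a unique optimal solution, the sum of the two covers. By strict complementarity \cite[Section 7.9]{Sch}, some optimal dual solution has no other tight edge. Outside $D(x)$ the two covers are tight on the same set of points, so they agree. This proves (2).

For (3), follow pairs of the two covers alternately from $x$. This path is self-avoiding, and it stops at an odd cycle of one cover. The other cover must pair the remaining vertices of that cycle along its edges, since otherwise the component would contain a second cycle.
\end{proof}

We need two geometric facts about an optimal packing $\varphi$. First, if $u$ has distinct tight neighbours $u_1,u_2\neq u$, then
\begin{equation}\label{eq:gromov}
2\varphi(u)\ge\|u-u_1\|+\|u-u_2\|-\|u_1-u_2\|\ge0 .
\end{equation}
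Second,
\begin{equation}\label{eq:empty}
\text{the interior of $B(v,\varphi(v))$ contains at most two points of $X$.}
\end{equation}
To see this, let $u\ne v$ lie in the interior. Then $\varphi(u)<0$, so $u$ is not on an odd cycle of the cover, and it has a partner $u'$ with $\varphi(u')>\|u-u'\|$. If $u'\ne v$, then $\varphi(u')+\varphi(v)>\|u'-v\|$, which is impossible. So $u$ is the partner of $v$.

By \eqref{eq:empty}, the following holds except with probability smaller than any power of $L$:
\begin{equation}\label{eq:radii}
\varphi(x)\le\log L\quad\text{for all $x\in X$ and all optimal packings $\varphi$.}
\end{equation}

\subsection{A local surgery}
Fix constants $R,N_0\ge1$ and $s_0>0$. A site $\xi\in R\Z^2$ is \emph{regular} if $B(\xi,100R)\subset\Omega$ and the following hold inside $B(\xi,100R)$.
\begin{itemize}
\item[(i)] Every ball of radius $R$ has at least three points of $X$ in its interior.
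\item[(ii)] There are at most $N_0$ points of $X$.
\item[(iii)] Any three distinct points of $X$ satisfy $\|u-u_1\|+\|u-u_2\|-\|u_1-u_2\|\ge2s_0$.
\end{itemize}
Sites are \emph{separated} if their mutual distances exceed $300R$. Choose $R$ large, and then $N_0$ large and $s_0$ small. Regularity then has probability as close to $1$ as we wish, and its range of dependence is bounded in units of $R$. A Peierls argument gives the following, except with probability $CL^2e^{-cr}$:
\begin{equation}\label{eq:peierls}
\begin{gathered}
\text{every curve of diameter at least $r/10$ in $\tfrac34\Omega$}\\
\text{meets $B(\xi,R)$ for $cr$ separated regular sites $\xi$.}
\end{gathered}
\end{equation}
If $\xi$ is regular, then (i) and \eqref{eq:empty} show that every ball of an optimal packing which meets $B(\xi,90R)$ has radius at most $R$.

A \emph{cut} is a quadruple $(v,y,y',z)$ of consecutive vertices, of one of two types.
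\begin{itemize}
\item[(S)] They lie on the stem of some $D(x)$, listed away from $x$, and $yy'$ is a pair of the cover of $X$. In this case $\varphi$ denotes a minimizer for $x$.
\item[(C)] They lie on an odd cycle of the cover of $X$. In this case $\varphi$ denotes an optimal packing.
\end{itemize}
The cut is \emph{regular at $\xi$} if $\xi$ is regular, the four points lie in $B(\xi,20R)$, and $\varphi(v),\varphi(y)\ge s_0$.

Say that a stem, or a cycle of length at least $13$, \emph{passes} a regular site $\xi$ if one of its edges meets $B(\xi,R)$. For a stem we exclude the first six and the last six edges. By \eqref{eq:gromov}, this edge and the five edges on each side of it join points with nonnegative radii. Proceeding outwards from $\xi$, we see that each has length at most $2R$. By \eqref{eq:gromov} and (iii), the stem or cycle then has a cut that is regular at $\xi$.

Given a regular cut, put $X^\circ=X\setminus\{y,y'\}$ and $t=\varphi(v)$. Let $T$ be the point of the segment $[v,y]$ at distance $t$ from $v$. For a small constant $c_1$, an \emph{exit} is a pair of points $a,a'\in B(T,c_1)$ such that
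\[
f(a,a'):=\tfrac12\big(\|v-a\|+\|v-a'\|-\|a-a'\|\big)=t .
\]
The surgery replaces $X$ by $X'=X^\circ\cup\{a,a'\}$.

\begin{lemma}\label{lem:surgery}
Keep $\varphi$ on $X^\circ$, and put $\varphi(a)=\|v-a\|-t$ and $\varphi(a')=\|v-a'\|-t$. Then $\varphi$ is an optimal packing of $X'$. If $X'$ is generic, the following hold in $X'$.
\begin{itemize}
\item In case (S), $D(x)$ is the old stem up to $v$, followed by the triangle $vaa'$, and $D(z)$ is the part of the old $D(x)$ from $z$ onwards. The packing $\varphi$ is a minimizer for both $x$ and $z$. If $\varphi$ was also a minimizer for a point whose lollipop was disjoint from $D(x)$, then it remains so, and that lollipop is unchanged.
\item In case (C), $D(z)$ is the old cycle from $z$ round to $v$, followed by the triangle $vaa'$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that there is room at $T$: for some constant $c>0$,
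\begin{equation}\label{eq:room}
\varphi(u)\le\|u-T\|-c\qquad(u\in X\setminus\{v,y\}).
\end{equation}
If $\|u-T\|>R+1$, this holds because balls that come near $T$ have radius at most $R$. Otherwise $\|u-T\|\ge s_0$, by (iii) for the points $u,v,y$. Also
\[
\varphi(u)\le\min\big(\|u-v\|-\|T-v\|,\ \|u-y\|-\|T-y\|\big).
\]
Both terms are at most $\|u-T\|$. They cannot both equal it, since the norm is strictly convex and $T-v$, $T-y$ point in opposite directions. These two vectors have norms in $[s_0,R]$, so compactness gives \eqref{eq:room}.

The new radii are at most $c_1$ in absolute value, and $\kappa\ge2\varphi(v)\ge2s_0$. So for small $c_1$, \eqref{eq:room} shows that $\varphi$ is a packing of $X'$. The three sides of $vaa'$ are tight. By Lemma \ref{lem:lp}, it remains to exhibit tight permutations.

In case (S), let $\pi$ and $\pi'$ be the covers of $X$ and $X\setminus\{x\}$.
\begin{itemize}
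\item For $X'$, take $\pi$ with $yy'$ replaced by $aa'$.
\item For $X'\setminus\{x\}$, take $\pi'$ on the stem before $v$, the triangle $vaa'$, and $\pi$ elsewhere.
\item For $X'\setminus\{z\}$, take $\pi'$ on the part of $D(x)$ beyond $z$, the pair $aa'$, and $\pi$ elsewhere.
\end{itemize}
If a point has a lollipop disjoint from $D(x)$, the cover of $X$ without that point contains the pair $yy'$, and we replace it by $aa'$.

In case (C), the old cycle leaves a path from $z$ to $v$ with an odd number of vertices. For $X'$, use the triangle and pair the remaining vertices along the path. For $X'\setminus\{z\}$, use the pair $aa'$ and pair the remaining vertices along the path. Keep the old cover elsewhere.
\end{proof}

\begin{lemma}\label{lem:measure}
Fix $X^\circ$, the points $v,z\in X^\circ$, the site $\xi$, and the type of cut. Let $\mathcal Y\subset(\R^2)^2$ be a measurable set of pairs $(y,y')$ for which $X$ is generic and $(v,y,y',z)$ is a cut of this type, regular at $\xi$. If a measurable set $\mathcal E$ contains all exits of all these cuts, then $|\mathcal Y|\le C|\mathcal E|$, where $|\cdot|$ is Lebesgue measure.
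\end{lemma}

\begin{proof}
Tightness gives
\[
h(y,y'):=\|v-y\|-\|y-y'\|+\|y'-z\|=t+\varphi(z).
\]
We claim that $t$ is a fixed affine function of $h$ on $\mathcal Y$, with slope $1$ or $\frac12$.

In case (S), the previous proof gives tight covers of $X^\circ$ and $X^\circ\setminus\{z\}$. So $2\varphi(z)=Z(X^\circ)-Z(X^\circ\setminus\{z\})$, which does not depend on $(y,y')$.

In case (C), all optimal packings agree on the cycle, so $2t=Z(X)-Z(X\setminus\{v\})$. Moreover,
\begin{align*}
Z(X)&=\|v-y\|+\|y-y'\|+\|y'-z\|+Z_*,\\
Z(X\setminus\{v\})&=2\|y-y'\|+Z(X^\circ\setminus\{v\}),
\end{align*}
where $Z_*$ is the least cost of a bijection $X^\circ\setminus\{v\}\to X^\circ\setminus\{z\}$. So $2t-h$ does not depend on $(y,y')$. This proves the claim.

Let $\tau$ be the set of values of $t$ on $\mathcal Y$. By strict convexity, $\nabla_yh$ vanishes only if $y-v$ and $y-y'$ point in the same direction. Condition (iii) excludes this, and also keeps the four points apart. By compactness, $h$ is uniformly smooth with $|\nabla h|\ge c$ near $\mathcal Y$. Hence $|\mathcal Y|\le C|\tau|$.

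Now fix $t\in\tau$ and a corresponding point $T$. Let $e$ be the unit vector from $v$ towards $T$. We have $f<t$ when $a$ and $a'$ are both within $c_1/10$ of $T-c_1e/2$. We have $f>t$ after translating both by $c_1e$. By the intermediate value theorem, $\mathcal E\cap\{f=t\}$ has three-dimensional measure at least $c$. Since $f$ is Lipschitz, the coarea formula gives $|\mathcal E|\ge c|\tau|$.
\end{proof}

\subsection{Lollipops are short}
\begin{lemma}\label{lem:stem}
For each $j\ge1$ and all $k\ge j$, the probability that some stem passes $k$ separated regular sites is at most $C_jL^2k^{-j}$.
\end{lemma}

\begin{proof}
For $0\le i\le j$, an \emph{$i$-pattern} consists of points $z_0,\dots,z_i\in X$, separated sites $\xi_1,\dots,\xi_j$, and cuts $q_{i+1},\dots,q_j$, with the following properties.
\begin{enumerate}
\item The lollipops $D(z_0),\dots,D(z_i)$ are disjoint, and one packing is a minimizer for all of $z_0,\dots,z_i$.
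\item For $1\le m\le i$, the ball $B(\xi_m,100R)$ contains $z_m$, the cycle of $D(z_{m-1})$, and at most $N_0$ points of $X$.
\item The cuts $q_{i+1},\dots,q_j$ lie in this order on the stem of $D(z_i)$, and each $q_m$ is regular at $\xi_m$.
\end{enumerate}
Let $\mathcal P_i$ be the number of $i$-patterns. In a $j$-pattern, each $z_{m-1}$ leaves a bounded number of choices for $\xi_m$ and $z_m$. So $\mathcal P_j\le C_j|X|$. On the event in the lemma, $\mathcal P_0\ge\binom kj$. It therefore suffices to show that $\mathbb E\mathcal P_i\le C\,\mathbb E\mathcal P_{i+1}$ for $i<j$.

Condition on $|X|$, and label the points so that they are independent and uniform. Fix the sites and the labels of all points named in an $i$-pattern, and write $q_{i+1}=(v,y,y',z)$. Fix also the positions of all points except $y$ and $y'$. Perform the surgery at $q_{i+1}$, giving $a,a'$ the labels of $y,y'$.

By Lemma \ref{lem:surgery}, whenever $X'$ is generic we obtain an $(i+1)$-pattern with $z_{i+1}=z$, in which the cycle of $D(z_i)$ is $vaa'$. The conditions at the other sites are unaffected, because the sites are separated. Almost every $(a,a')$ gives a generic $X'$. So by Lemma \ref{lem:measure}, the probability of the labelled $i$-pattern is at most $C$ times the probability of this labelled $(i+1)$-pattern with this labelled triangle.

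An $(i+1)$-pattern determines the triangle, and hence the labels of $v,y,y'$ up to order. Summing over labels and sites completes the proof.
\end{proof}

\begin{prop}\label{prop:short}
Fix $\beta\in(0,1)$ and $P>0$, and let $r=L^\beta$. For large $L$, with probability at least $1-L^{-P}$, every $x\in X\cap\frac23\Omega$ satisfies $\operatorname{diam}D(x)\le r$.
\end{prop}

\begin{proof}
Call an event negligible if its probability is smaller than any power of $L$. We may assume \eqref{eq:radii}, \eqref{eq:peierls} and $|X|\le5L^2$. Tight edges then have length at most $2\log L$.

If $\operatorname{diam}D(x)>r$, then either the stem without its end edges, or the cycle, contains a path of diameter at least $r/10$ in $\frac34\Omega$. For the stem this is negligible, by \eqref{eq:peierls} and Lemma \ref{lem:stem}.

Let $\mathcal C$ be the event that an odd cycle of the cover of $X$ contains such a path. This cycle passes $cr$ separated regular sites. Perform a surgery of type (C) at one of them. By Lemma \ref{lem:surgery}, the stem of $D(z)$ in $X'$ passes all the others. Given $X'$, there are at most $C|X|$ choices for $\xi$ and for the labels of $(v,y,y',z)$, because $z$ determines the triangle. We apply Lemma \ref{lem:measure} with fixed labels, as in the previous proof. It bounds $\Prob[\mathcal C]$, up to a negligible term, by $CL^2$ times the probability that some stem passes $cr-1$ separated regular sites. So $\mathcal C$ is negligible.

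Finally, the cycle of $D(x)$ may belong to the cover of $X\setminus\{x\}$. By the Mecke formula, the expected number of $x$ for which $X\setminus\{x\}$ satisfies $\mathcal C$ is $4L^2\,\Prob[\mathcal C]$.
\end{proof}

\subsection{Near ties}
Fix an optimal permutation $\pi$ of $X$. Every optimal packing is tight on $\pi$, so
\begin{equation}\label{eq:pm}
\varphi^+(x)+\varphi^-(\pi x)=w(x,\pi x).
\end{equation}
Define the \emph{slack}
\[
s(x,y)=w(x,y)-\varphi^+(x)-\varphi^-(y).
\]
It is nonnegative, as one sees from a packing with $\varphi(x)=\varphi^+(x)$. By \eqref{eq:pm} and Lemma \ref{lem:lp},
\begin{equation}\label{eq:slack}
2s(x,y)=2w(x,y)-2w(x,\pi x)+Z(X\setminus\{y\})-Z(X\setminus\{\pi x\}).
\end{equation}
Put $\eta=L^{-1/4}$, and call $x$ \emph{critical} if $0<s(x,y)<\eta$ for some $y$. We show that critical points do not cluster. The argument is a geometric version of the isolation lemma \cite{MVV}.

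\begin{lemma}\label{lem:sublevel}
There is $N\geq1$ such that the following holds for all small $\delta>0$. Let $a_1,\dots,a_m\in[0,1]^2$, with $m\le6$, be at mutual distances at least $\delta$. Let $c_1,\dots,c_m$ be nonzero integers with $|c_i|\le6$, and let $\theta\in\R$. Then
\[
\Big|\Big\{u\in[0,1]^2:\ \Big|\sum_ic_i\|u-a_i\|-\theta\Big|\le\delta^N\Big\}\Big|\le C\delta .
\]
\end{lemma}

\begin{proof}
The sum is analytic away from the $a_i$ and is not differentiable at them, so it is not constant on any disc. By compactness, for each $\delta$ there is a positive tolerance at which none of these sublevel sets contains a disc of radius $\delta$.

The norm is globally subanalytic, so the supremum of such tolerances is a globally subanalytic function of $\delta$. A positive function of this kind exceeds a power of $\delta$ near $0$ \cite{vdDM}. With that power as tolerance, each sublevel set lies within $\delta$ of its boundary. The boundaries form a bounded subanalytic family of sets of dimension at most one. Their $\delta$-neighbourhoods therefore have area at most $C\delta$ \cite{YC}.
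\end{proof}

\begin{prop}\label{prop:ties}
Given $P$, there are $k\geq1$ and $\beta\in(0,\frac1{100})$ with the following property, where $r=L^\beta$. For large $L$, with probability at least $1-L^{-P}$, no square of side $200kr$ in $\frac35\Omega$ contains $2k$ critical points at mutual distances at least $20r$.
\end{prop}

\begin{proof}
Put $\delta=L^{-1/(4N)}$, so that $\delta^N=\eta$, and put $\rho=1000kr$. It suffices to treat a fixed square $Q$ of side $\rho$ whose middle half contains the critical points, at the cost of a factor $L^2$. We may assume \eqref{eq:radii}, the conclusion of Proposition \ref{prop:short}, and that $Q$ has at most $r^3$ points.

Let $0<s(x,y)<\eta$. Expand \eqref{eq:slack} as an integer combination of distances and $\kappa$. The two covers in \eqref{eq:slack} agree outside $D(y)\cup D(\pi x)$, so only points within $3r$ of $x$ remain. The coefficients sum to zero and the value is not zero. Hence some distance has a nonzero coefficient; let $u$ be one of its endpoints. The distances involving $u$ contribute a function $\sum_ic_i\|u-a_i\|$, with $m$ and $c_i$ as in Lemma \ref{lem:sublevel}.

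Suppose there are $2k$ critical points as in the statement. For at least $k$ of them two of the $a_i$ are within $\delta\rho$, or for at least $k$ of them no two are. In the first case $Q$ contains $k$ disjoint pairs of points at distance at most $\delta\rho$. This has probability at most $(C\delta^2\rho^4)^k$.

In the second case we have pairs $(x_l,y_l)$ and points $u_l$, for $1\le l\le k$. Use the Mecke formula to integrate over $u_1,\dots,u_k\in Q$, with the set $X^*$ of all other points fixed. Make a record of the following data:
\begin{itemize}
\item the identities of the points $x_l$, $\pi x_l$ and $y_l$;
\item the image and preimage of each of $u_1,\dots,u_k$, in each of the $2k$ optimal permutations that occur in \eqref{eq:slack}.
\end{itemize}
All recorded points lie in $Q$, so there are at most $r^{Ck^2}$ records.

Given the record, each value of $Z$ is the sum of the recorded terms and the least cost of a bijection between two specified subsets of $X^*$. This least cost does not depend on $u_1,\dots,u_k$. In the expression for $s(x_l,y_l)$ the terms involving $u_{l'}$ with $l'\ne l$ cancel, since the two covers agree near $u_{l'}$. Thus each $u_l$ lies in a set of the form
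\[
\Big\{u\in Q:\ \Big|\sum_ic_i\|u-a_i\|-\theta\Big|\le2\eta\Big\},
\]
which is determined by $X^*$ and the record. By Lemma \ref{lem:sublevel} and scaling, this set has area at most $C\delta\rho^2$.

The total probability is at most $C_kL^2r^{Ck^2}\delta^k$, plus terms smaller than any power of $L$. Choose $k$ with $\delta^k\le L^{-P-4}$, and then $\beta$ so small that $r^{Ck^2}\le L$.
\end{proof}

\subsection{Completion of the proof}
Assume \eqref{eq:radii} and the conclusions of Propositions \ref{prop:short} and \ref{prop:ties}, with $P+1$ in place of $P$. Let $\sigma:X\setminus\{y\}\to X\setminus\{x\}$ be a bijection. Summing \eqref{eq:pm} gives $\sum(\varphi^++\varphi^-)=Z(X)$. Hence the cost of $\sigma$ is
\begin{equation}\label{eq:cost}
Z(X)-\varphi^+(y)-\varphi^-(x)+\sum_{u\ne y}s(u,\sigma u)\ \ge\ Z(X)-2\log L+\sum_{u\ne y}s(u,\sigma u).
\end{equation}
This proves the first assertion of Theorem \ref{thm:assign}.

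Now let $|x|\le L/4$ and $|y|\ge L/2$. Put $u_0=\pi^{-1}x$ and $u_{i+1}=\pi^{-1}\sigma u_i$. This sequence is self-avoiding and ends at $y$. Give step $i$ the slack $s_i=s(u_i,\pi u_{i+1})$. By \eqref{eq:radii}, $|u_0-x|\le C\log L$, and step $i$ has length at most $C(s_i+\log L)$. We consider the sequence only until it first reaches $\{|u|\ge L/2\}$.

Suppose $s_i=0$, and let $\varphi$ be any minimizer for $\pi u_i$. Then $\varphi(u_i)=\varphi^+(u_i)$ by \eqref{eq:pm}, so
\[
\varphi(\pi u_{i+1})\le w(u_i,\pi u_{i+1})-\varphi^+(u_i)=\varphi^-(\pi u_{i+1}).
\]
Thus the edge from $u_i$ to $\pi u_{i+1}$ is tight, and $\varphi$ is also a minimizer for $\pi u_{i+1}$. By induction and Lemma \ref{lem:lp}(2), a run of steps of zero slack starting at $u_i$ stays in $D(\pi u_i)$. Such a run has diameter at most $r$.

Cut the sequence into consecutive pieces, each ending when it first reaches distance $50kr$ from its starting point. Suppose every step of a complete piece has slack less than $\eta$. Then the piece meets a critical point each time its distance from the start grows by $3r$. This produces $2k$ critical points at mutual distances at least $20r$, contrary to Proposition \ref{prop:ties}. So every complete piece has total slack $s\ge\eta$. Its displacement is at most $50kr+C(s+\log L)\le Ckrs/\eta$.

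The last, incomplete piece has displacement less than $50kr$, and the whole sequence has displacement at least $L/5$. Therefore
\[
\sum_is_i\ge\frac{\eta L}{Ckr}\ge cL^{0.74}.
\]
Together with \eqref{eq:cost}, this proves the second assertion. \qed

\begin{thebibliography}{99}
\bibitem{AG} M. Aizenman and G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, J. Stat. Phys. 63 (1991).
\bibitem{And} P. W. Anderson, Absence of diffusion in certain random lattices, Phys. Rev. 109 (1958).
\bibitem{BK} J. Bourgain and C. Kenig, On localization in the continuous Anderson--Bernoulli model in higher dimension, Invent. Math. 161 (2005).
\bibitem{BLMS} L. Buhovsky, A. Logunov, E. Malinnikova and M. Sodin, A discrete harmonic function bounded on a large portion of $\Z^2$ is constant, Duke Math. J. 171 (2022).
\bibitem{CKM} R. Carmona, A. Klein and F. Martinelli, Anderson localization for Bernoulli and other singular potentials, Comm. Math. Phys. 108 (1987).
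\bibitem{DS} J. Ding and C. Smart, Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice, Invent. Math. 219 (2020).
\bibitem{vDK} H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model, Comm. Math. Phys. 124 (1989).
\bibitem{vdDM} L. van den Dries and C. Miller, Geometric categories and o-minimal structures, Duke Math. J. 84 (1996).
\bibitem{FS} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, Comm. Math. Phys. 88 (1983).
\bibitem{Imb} J. Imbrie, Localization and eigenvalue statistics for the lattice Anderson model with discrete disorder, arXiv:1705.01916.
\bibitem{Kir} W. Kirsch, An invitation to random Schr\"odinger operators, Panor. Synth\`eses 25 (2008).
\bibitem{Li} L. Li, Anderson--Bernoulli localization at large disorder on the 2D lattice, Comm. Math. Phys. 393 (2022).
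\bibitem{LLZ} L. Li, S. Liu and L. Zhang, Localization near the edge for the lattice Anderson--Bernoulli model in general dimension, arXiv:2609.30209.
\bibitem{LZ} L. Li and L. Zhang, Anderson--Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle, Duke Math. J. 171 (2022).
\bibitem{Lif} I. M. Lifshitz, The energy spectrum of disordered systems, Adv. Phys. 13 (1964).
\bibitem{LSZ} S. Liu, Y. Shi and Z. Zhang, Anderson localization for the hierarchical Anderson--Bernoulli model on $\Z^d$, arXiv:2604.18989.
\bibitem{MS} E. Michta and G. Slade, Asymptotic behaviour of the lattice Green function, ALEA 19 (2022).
\bibitem{MVV} K. Mulmuley, U. Vazirani and V. Vazirani, Matching is as easy as matrix inversion, Combinatorica 7 (1987).
\bibitem{OAI} OpenAI, Pure-point spectrum for the two-dimensional Anderson model at every positive disorder, preprint (2026), github.com/openai/math.
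\bibitem{Sch} A. Schrijver, Theory of Linear and Integer Programming, Wiley, 1986.
\bibitem{Was} J. W\"astlund, Replica symmetry of the minimum matching, Ann. of Math. 175 (2012).
\bibitem{YC} Y. Yomdin and G. Comte, Tame Geometry with Application in Smooth Analysis, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}
\end{document}
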